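# Locality, truncation and continuity for long-range percolation with arbitrary kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** Moreno Alonso and Komjáthy proved that the critical point of long-range percolation is local for heavy-tailed kernels on transitive graphs of polynomial growth. We prove locality for every irreducible kernel on every transitive graph of superlinear growth. This solves the truncation problem in the same generality. When the growth is at least cubic, we also prove that there is no infinite cluster at criticality, again for every irreducible kernel.

## 1. Introduction

A *model* $(G,J)$ consists of an infinite, connected, locally finite graph $G=(V,E)$ with root $o$, and a kernel $J(x,y)=J(y,x)\in[0,\infty)$ on pairs of distinct vertices. The automorphisms of $G$ that preserve $J$ are required to act transitively. Under $P_\beta$, each pair is open independently with probability $1-e^{-\beta J(x,y)}$. Let $K(A)$ be the union of the open clusters meeting $A$, and put
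$$\theta(\beta)=P_\beta(|K(o)|=\infty),\qquad \beta_c=\inf\{\beta:\theta(\beta)>0\},\qquad \|J\|=\sum_yJ(o,y)\le\infty .$$

The kernel is *irreducible* if the pairs with $J>0$ connect $V$. Let $B_G(r)$ be the ball of radius $r$ about $o$. The growth of $G$ is *superlinear* if $|B_G(r)|/r\to\infty$, and *at least cubic* if $|B_G(r)|\ge cr^3$. By the theorems of Gromov and Trofimov, the growth is always linear, quadratic or at least cubic.

We write $(G_n,J_n)\to(G,J)$ if for every $R$ there are, for large $n$, rooted isomorphisms $\iota_n:B_G(R)\to B_{G_n}(R)$ with $J_n(\iota_nx,\iota_ny)\to J(x,y)$ for all $x,y\in B_G(R)$. This is the convergence used in [19].

### Previous results

*Locality.* Easo and Hutchcroft [10] proved Schramm's locality conjecture for nearest-neighbour percolation. Moreno Alonso and Komjáthy [19] proved locality of $\beta_c$ and truncation when $G$ has polynomial growth of degree $d\ge2$ and $J(x,y)=\Omega(d_G(x,y)^{-d\alpha})$ with $\alpha<2$. With a matching upper bound on $J$, they also proved joint continuity of $\theta$.

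*Truncation on $\mathbb Z^d$.* This is known for exponential decay (Meester and Steif [18]) and for decay $|x|^{-s}$ with $d<s<2d$ (Berger [5]). It is also known for lattice-symmetric kernels with $J=O(|x|^{-2d})$ (Bäumler [4]) and for non-summable kernels (Hartarsky, Severo and Teixeira [13]).

*Criticality.* For heavy tails, $\theta(\beta_c)=0$ is due to Berger [5] and Hutchcroft [14]. The nearest-neighbour case was settled in 2026, on $\mathbb Z^d$ through the Kozma–Nitzan inequality (see [12, 16]) and on quasi-transitive graphs in [22]. Pei [23], extending [3], treated kernels on $\mathbb Z^d$, $d\ge2$, that have all lattice symmetries, are positive on nearest neighbours, and satisfy $\liminf_n n^d\sum_{|x|>n}J(0,x)=0$. The decay $|x|^{-2d}$ is left open there.

### New results

**Theorem 1 (locality).** *Let $(G_n,J_n)\to(G,J)$, where each $G_n$ has superlinear growth and $J$ is irreducible.*

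*(a) $\limsup_n\beta_c(G_n,J_n)\le\beta_c(G,J)$.*

*(b) Suppose also that $\|J_n\|\to\|J\|$, which is automatic if $\|J\|=\infty$. Then $\beta_c(G_n,J_n)\to\beta_c(G,J)$. Moreover $\theta_n(\beta_n)\to\theta(\beta)$ whenever $\beta_n\to\beta\in(0,\infty)$, except possibly when $\beta=\beta_c(G,J)$ and $\theta(\beta_c)>0$.*

**Theorem 2 (continuity).** *If $G$ has at least cubic growth and $J$ is irreducible, then $\theta(\beta_c)=0$.*

**Corollary 3 (truncation).** *If $G$ has superlinear growth and $J$ is irreducible, then $\beta_c(G,J\mathbf 1_{d_G\le n})\to\beta_c(G,J)$.*

Corollary 3 is a special case of Theorem 1. For the last result, let $\Phi_G(k)=\min\{|\partial_GS|:k\le|S|<\infty\}$, where $\partial_G$ denotes the edge boundary.

**Theorem 4 (finite clusters).** *Let $G$ have superlinear growth, let $J$ be irreducible, and let $\beta_0>\beta_c$. There are $c,C>0$ such that $P_\beta(k\le|K(o)|<\infty)\le Ce^{-c\Phi_G(k)}$ for all $k\ge1$ and $\beta\ge\beta_0$.*

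Theorem 1 removes both the decay assumption and the polynomial growth assumption from [19, Theorems 1.1 and 1.4]. Theorems 1 and 2 and Corollary 3 are new even on $\mathbb Z^d$. In particular, Theorem 2 settles the decay $|x|^{-2d}$ for all $d\ge3$. For growth of degree $d$, Theorem 4 gives the exponent $k^{(d-1)/d}$. This matches the lower bound of [19, Theorem 1.6] for $1+1/d<\alpha<2$, where [20] obtains the upper bound only for large $\beta$.

We do not prove $\theta(\beta_c)=0$ for general kernels when the growth is exactly quadratic. This is the only case in which the exception in Theorem 1(b) could occur. It does not occur for the kernels of [19], by [19, Theorem 1.3].

**On the hypotheses.** The cylinders $\mathbb Z\times\mathbb Z/n\mathbb Z$ show that superlinear growth is needed. The kernel $|x|^{-2}$ supported on one axis of $\mathbb Z^3$ shows that irreducibility is needed [2].

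For $\|J\|<\infty$, the condition $\|J_n\|\to\|J\|$ says that the tails of the $J_n$ are uniformly small. This is what the proof in [19] uses, although its stated hypothesis is only that $\|J_n\|$ is bounded. Boundedness is not enough. On $\mathbb Z^d$, the kernels $J_n=J+M\mathbf 1_{d_G\le n}/|B_G(n)|$ converge to $J$, while $\limsup\beta_c(J_n)\le1/M$ by Penrose's spread-out limit theorem [24].

### Methods and credit

Lemmas 7 and 8 adapt the "many touches" argument of Diskin, Easo, Radhakrishnan, Sudakov and Tassion [8], which uses a cluster repulsion idea of Hutchcroft [15]. We run it with large finite clusters as targets, count how many of them are absorbed, and iterate.

Theorem 2 rests on a new entropy inequality, Lemma 10. It is combined with the bound of Aizenman, Kesten and Newman [1], in the decision-tree form of [21]. Passing from two distant clusters to two adjacent ones goes back to Cerf [6]. Doing so by repeated subdivision and entropy estimates appears in [22], for superpolynomial growth. Related three-point inequalities are due to Gladkov [11].

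We use neither the theorem of [10] nor the Kozma–Nitzan inequality.

## 2. Preliminaries

Given finite weights $w\ge0$ on the pairs of a countable set, let $P_w$ open each pair $e$ independently with probability $1-e^{-w(e)}$. The union of independent samples of $P_w$ and $P_{w'}$ has law $P_{w+w'}$. For disjoint sets, put $w(A,B)=\sum_{x\in A,y\in B}w(x,y)$.

To *explore* $K(A)$, fix an enumeration of the pairs of positive weight and start with current set $A$. Repeatedly test the first untested pair with exactly one endpoint in the current set. Its other endpoint, the *head*, is added if the pair is open. The current set increases to $K(A)$, and every pair of positive weight leaving $K(A)$ is eventually tested.

**Lemma 5.** *Let $H$ be a connected transitive graph of degree $\Delta<\infty$.*

*(i) If $H$ has superlinear growth, then $|\partial_HS|\ge\frac16\sqrt{|S|/\Delta}$ for every finite $S$.*

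*(ii) If $H$ has at least cubic growth, there is $C$ with the following property. For every integer $R\ge1$ and vertex $x$, one can choose a random walk $\gamma_x$ in $H$ from $x$, with between $1$ and $R$ steps, so that for all $x,y,v$,*
$$P(\gamma_x\text{ ends at }y)\le CR^{-3},\qquad \sum_zE[\text{number of steps of }\gamma_z\text{ starting at }v]\le R .$$

*Proof.* For unimodularity and the mass-transport principle, see [17, Chapter 8].

Suppose that $H$ is not unimodular. Then some orbit of oriented edges has out-degree different from its in-degree, both being the same at all vertices. Summing the difference over $S$ gives $|\partial S|\ge|S|$, and hence (i). By Cheeger's inequality, simple random walk has spectral radius less than $1$. Its transition matrix is symmetric, so $R$ steps of it satisfy (ii).

Now let $H$ be unimodular. For (ii), take a uniform geodesic from $x$ to a uniform vertex other than $x$ within distance $R$. The second bound is the mass-transport principle.

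For (i), we use the Coulhon–Saloff-Coste inequality [17, Lemma 10.46]:
$$|\partial S|\ge \frac{|S|}{2\rho(2|S|)},\qquad \rho(m)=\min\{r:|B_H(r)|\ge m\}.\tag{1}$$
It shows that $|\partial S|\to\infty$ as $|S|\to\infty$. We make this uniform by an uncrossing argument in the spirit of [7].

Let $\mu(r)$ be the least boundary size of a finite set containing the ball $B(x,r)$. Since $|\partial(S\cup S')|+|\partial(S\cap S')|\le|\partial S|+|\partial S'|$, the union of two minimisers is a minimiser. Minimisers have bounded size, so there is a largest one, $S_r(x)$.

Suppose $\mu(r+1)=\mu(r)$. Then $S_r(x)\supseteq S_{r+1}(x)\supseteq B(y,r)$ for each neighbour $y$ of $x$, so $S_r(x)\subseteq S_r(y)$. By symmetry and connectedness, the finite set $S_r(x)$ does not depend on $x$, which is absurd. Therefore $\mu(r)\ge r+1$.

The sets $\partial B_H(j)$, $j\le r$, are disjoint, so $\Delta|B_H(r)|\ge r^2/2$. Thus $\rho(2s)\le3\sqrt{\Delta s}$, and (1) gives (i). ∎

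**The backbone.** Let $J$ be irreducible. Choose $R_0$ and $j_0>0$ so that every $G$-neighbour of $o$ is joined to $o$, inside $B_G(R_0)$, by a path of pairs with $J>j_0$. The *backbone* $H$ is the graph of all pairs with $d_G\le2R_0$ and $J>j_0$.

The backbone is connected, transitive and locally finite, and its metric is bi-Lipschitz equivalent to $d_G$. So it inherits superlinear or cubic growth from $G$. Also $\Phi_H\ge c\,\Phi_G$, since every edge of $\partial_GS$ is within bounded distance of an edge of $\partial_HS$.

**Lemma 6.** *If $\theta=\theta(\beta)>0$, then $\sup_{|B|=b}P_\beta(|K(B)|<\infty)\to0$ as $b\to\infty$.*

*Proof.* Fix $0<\eta<\theta/4$. Approximate $\{|K(o)|=\infty\}$, up to probability $\eta$, by an event determined inside some $B_G(r)$. Transport it by symmetries to events $E_x$.

The set $B$ contains $m\ge b/|B_G(2r)|$ points at mutual distances greater than $2r$, and their events $E_x$ are independent. The probability that fewer than $\theta m/2$ of them occur tends to $0$ as $b\to\infty$. If at least $\theta m/2$ occur and $K(B)$ is finite, then at least $\theta m/2$ of the approximations are wrong. By Markov's inequality this has probability at most $2\eta/\theta$. Let $\eta\to0$. ∎

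## 3. A finite-size criterion

In this section $H$ is any locally finite graph on a countably infinite set $V$, and $\Phi=\Phi_H$. Fix $a\in(0,1]$. All weights $w$ satisfy $w\ge a$ on the edges of $H$, and $\sum_yw(x,y)<\infty$ for each $x$. No symmetry is assumed.

For $\varepsilon\in(0,1]$ and an integer $b\ge1$, put
$$\eta=\frac{\varepsilon a}{32},\qquad \lambda=\frac{\log(1/\eta)}{\varepsilon},\qquad \delta(\varepsilon)=\eta^2e^{-1-\lambda},$$
$$\ell=\Big\lceil\frac1\eta\Big(\frac2{\varepsilon a}\Big)^b\Big\rceil,\qquad \kappa(\varepsilon,b)=\frac{\varepsilon a}{4(\ell+1)} .$$
For real $N\ge1$, say that $w$ satisfies $\mathsf{Big}(\varepsilon,b,N)$ if
$$P_w(|K(B)|<N)\le\delta(\varepsilon)$$
whenever $B$ is the vertex set of a self-avoiding $H$-path with $b$ vertices.

**Lemma 7.** *Suppose $w$ satisfies $\mathsf{Big}(\varepsilon,b,N)$. Let $S$ be finite and nonempty, and let $j\ge0$ be an integer with $j(\ell+1)\le\Phi(|S|)$. Let $X_S$ be the union of the clusters of size at least $N$ in the configuration restricted to $V\setminus S$. Then*
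$$P_{(1+2\varepsilon)w}\big(w(S,X_S)\ge ja\big)\ge(1-4\eta)^j .$$

*Proof.* For finite $\Lambda\supseteq S$, let $X^\Lambda$ be the union of the clusters in $V\setminus S$ that have size at least $N$ or meet $V\setminus\Lambda$. As $\Lambda\uparrow V$ we have $w(S,X^\Lambda)\downarrow w(S,X_S)$, because $w(S,V\setminus S)<\infty$. So it suffices to prove the bound for $X^\Lambda$.

By Menger's theorem there are $j(\ell+1)$ edge-disjoint self-avoiding $H$-paths from $S$ to $V\setminus\Lambda$, each meeting $S$ only at its first vertex. Write the configuration as $\omega\cup\sigma\cup\xi$, where $\omega\sim P_w$ and $\sigma,\xi\sim P_{\varepsilon w}$ are independent.

We grow a set $T\subseteq X^\Lambda$ in rounds, starting from $T=V\setminus\Lambda$. We stop when a round fails or when $w(S,T)\ge ja$. Each round uses $\ell$ of the paths, and a successful round increases $w(S,T)$ by at least $a$. At the start of a round:

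- $\omega$ has been revealed only on pairs meeting $T$;
- $\xi$ has been revealed only on pairs inside $T$;
- $\sigma$ has been revealed only on paths already used.

It suffices to construct a round that succeeds with conditional probability at least $1-4\eta$.

*A dichotomy.* Let $U=V\setminus(S\cup T)$. For $B\subseteq U$, let $C(B)$ be the cluster of $B$ in $\omega$ restricted to $U$. Consider the events
$$E_1(B)=\{w(C(B),S)\ge a\},\qquad E_2(B)=\{|C(B)|\ge N\ \text{ or }\ w(C(B),T)\ge\lambda\}.$$
They are increasing in $B$ and in $\omega|_U$, which is unrevealed.

In a fresh sample of $P_w$, suppose that neither event occurs and that all pairs from $C(B)$ to $S\cup T$ are closed. Then $|K(B)|<N$. So if $B\subseteq U$ consists of $b$ consecutive vertices of a path, Harris's inequality gives
$$P(E_1(B)^c)\,P(E_2(B)^c)\le e^{a+\lambda}\delta(\varepsilon)\le\eta^2.\tag{2}$$

*Seeds.* Since $w(S,T)<ja$, fewer than $j$ paths have their second vertex in $T$, and at most $(j-1)\ell$ paths have been used. Choose $\ell$ other paths.

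Write one of them, up to its first visit to $T$, as $x_0,\dots,x_{r+1}$. Here $r\ge1$ and $x_1,\dots,x_r\in U$. Put $B_m=\{x_i:\max(1,m-b+1)\le i\le m\}$ for $1\le m\le r$. If $m\le b$, then $x_1\in B_m$, so $E_1(B_m)$ is certain.

Let $m$ be the largest index with $P(E_1(B_m))\ge1-\eta$. The *seed* of the path is the subpath with vertex set $B_m\cup\{x_{m+1}\}$. It has at most $b$ edges. Let $B$ be its set of vertices in $U$. Then $P(E_1(B))\ge1-\eta$, and one of two cases holds.

- If $m=r$, the seed meets $T$.
- If $m<r$, then $P(E_1(B_{m+1})^c)>\eta$. This forces $|B_{m+1}|=b$, so (2) gives $P(E_2(B))\ge1-\eta$.

*The round.* Reveal $\sigma$ on the $\ell$ seeds. The round fails if no seed is entirely open, which has probability at most $\exp(-\ell(\varepsilon a/2)^b)\le\eta$. Otherwise take the first open seed, explore $C=C(B)$, and reveal $\xi$ between $C$ and $T$. The round succeeds if $w(C,S)\ge a$ and at least one of the following holds:

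- the seed meets $T$;
- $|C|\ge N$;
- a $\xi$-open pair joins $C$ to $T$.

The total failure probability is at most $3\eta+e^{-\varepsilon\lambda}=4\eta$. The set $C$ is connected in $\omega\cup\sigma$, so on success $C\subseteq X^\Lambda$. Replace $T$ by $T\cup C$. This preserves the three conditions on revealed pairs. ∎

**Lemma 8.** *If $w$ satisfies $\mathsf{Big}(\varepsilon,b,N)$, then for every finite nonempty $A$ and every $k\ge1$,*
$$P_{(1+3\varepsilon)w}(|K(A)|=k)\le2^{1+k/N}e^{-\kappa(\varepsilon,b)\Phi(k)} .$$

*Proof.* Let $\omega\sim P_{(1+2\varepsilon)w}$ and $\zeta\sim P_{\varepsilon w}$ be independent. Let $K$ be the cluster of $A$ in $\omega\cup\zeta$, and let $X$ be the union of the $\omega$-clusters of size at least $N$. Put $j=\lfloor\Phi(k)/(\ell+1)\rfloor$ and
$$\mathcal E=\{|K|=k,\ w(K,X\setminus K)\ge ja\}.$$
The event $K=S$ depends only on pairs meeting $S$, and on it $X\setminus K=X_S(\omega)$. Since $1-4\eta\ge e^{-\varepsilon a/4}$, Lemma 7 gives
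$$P(\mathcal E)\ge e^{-\varepsilon aj/4}P(|K|=k).\tag{3}$$

Now condition on $\omega$ and explore $K$ by testing pairs in $\zeta$. Start from the $\omega$-cluster of $A$, and add the whole $\omega$-cluster of the head after each open test.

Define a process $M$ starting at $1$. At each test of a pair $e$ whose head lies in $X$, multiply $M$ by $1/2$ if $e$ is open and by $e^{\varepsilon w(e)/2}$ if it is closed. With $x=\varepsilon w(e)$, the mean multiplier is
$$\tfrac12(1-e^{-x})+e^{-x/2}=1-\tfrac12(1-e^{-x/2})^2\le1 .$$
So $M$ is a nonnegative supermartingale.

On $\mathcal E$, at most $k/N$ of these tests are open, since each open one adds at least $N$ vertices. All pairs of positive weight from $K$ to $X\setminus K$ are tested and found closed. Hence $\lim M\ge2^{-k/N}e^{\varepsilon aj/2}$ on $\mathcal E$, and so $P(\mathcal E)\le2^{k/N}e^{-\varepsilon aj/2}$. Combine this with (3), using $j\ge\Phi(k)/(\ell+1)-1$. ∎

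If $\Phi(k)\ge c\sqrt k$, Lemma 8 turns clusters of size $N$ into clusters of size $N^{3/2}$. We now iterate this. Put $f(m)=\sum_{k\ge m}e^{-k^{1/4}}$, the sum being over integers.

**Proposition 9.** *There is $N_*=N_*(a,c,\varepsilon,b)$ with the following property. Suppose $\Phi(k)\ge c\sqrt k$ for all $k$, and $w$ satisfies $\mathsf{Big}(\varepsilon,b,N)$ for some $N\ge N_*$. Then for every vertex $x$,*
$$P_{e^{6\varepsilon}w}(|K(x)|=\infty)\ge P_w(|K(x)|\ge N)-f(N).$$

*Proof.* For $i\ge0$, set
$$\varepsilon_i=\frac{\varepsilon}{(i+1)^2},\qquad N_i=N^{(3/2)^i},\qquad w_0=w,\qquad w_{i+1}=(1+3\varepsilon_i)w_i .$$
Then $w_i\le e^{6\varepsilon}w$ for all $i$.

Let $b_0=b$ and $\kappa_0=\kappa(\varepsilon,b)$. Choose $k_0$ so that $2e^{-c\kappa_0\sqrt k/2}\le e^{-k^{1/4}}$ for $k\ge k_0$. For $i\ge1$, let $b_i$ be the least integer $\ge k_0$ with $f(b_i)\le\delta(\varepsilon_i)$, and let $\kappa_i=\kappa(\varepsilon_i,b_i)$.

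These constants do not depend on $N$. Moreover $\log(1/\delta(\varepsilon_i))$, hence $b_i$, hence $\log(1/\kappa_i)$, grow at most polynomially in $i$. So we can choose $N_*$ such that for $N\ge N_*$,
$$c\kappa_i\ge4N_i^{-1/4}\qquad\text{for all }i\ge0.\tag{4}$$

We prove by induction that $w_i$ satisfies $\mathsf{Big}(\varepsilon_i,b_i,N_i)$. Assume this for all indices up to $i$. For $k<N_{i+1}$, (4) gives $k/N_i\le\sqrt k\,N_i^{-1/4}\le c\kappa_i\sqrt k/2$. Lemma 8 therefore gives
$$P_{w_{i+1}}(|K(A)|=k)\le2e^{-c\kappa_i\sqrt k/2}\qquad(k<N_{i+1}).\tag{5}$$
By (4), the right side is at most $e^{-k^{1/4}}$ when $k\ge N_i$. By monotonicity in the weights,
$$P_{w_{i+1}}(|K(A)|<N_{i+1})\le P_{w_i}(|K(A)|<N_i)+\sum_{\max(N_i,|A|)\le k<N_{i+1}}e^{-k^{1/4}}.\tag{6}$$

If $|A|\ge k_0$, then (5) at index $0$ gives $P_{w_1}(|K(A)|<N_1)\le\sum_{|A|\le k<N_1}e^{-k^{1/4}}$. Applying (6) at indices $1,\dots,i$ yields
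$$P_{w_{i+1}}(|K(A)|<N_{i+1})\le f(|A|).$$
Taking $|A|=b_{i+1}$ completes the induction.

Finally, (6) with $A=\{x\}$ gives $P_{e^{6\varepsilon}w}(|K(x)|<N_i)\le P_w(|K(x)|<N)+f(N)$ for every $i$. Let $i\to\infty$. ∎

## 4. Proofs of Theorems 4 and 1

If $\|J\|=\infty$, every vertex has infinite open degree for every $\beta>0$. In that case $\beta_c=0$ and $\theta=1$ on $(0,\infty)$.

**Proof of Theorem 4.** We may assume $\|J\|<\infty$. Let $H$ be the backbone. Choose $\varepsilon\in(0,1]$ with $\beta_1=\beta_0/(1+3\varepsilon)>\beta_c$, and put $a=\min(1,\beta_1j_0)$.

By Lemma 6 there is $b$ such that $\beta_1J$ satisfies $\mathsf{Big}(\varepsilon,b,N)$ for every $N$. The same then holds for $\beta J/(1+3\varepsilon)$ whenever $\beta\ge\beta_0$. Letting $N\to\infty$ in Lemma 8 gives $P_\beta(|K(o)|=m)\le2e^{-\kappa\Phi_H(m)}$. Thus
$$P_\beta(k\le|K(o)|<\infty)\le2e^{-\kappa\Phi_H(k)/2}\sum_{m\ge1}e^{-\kappa\Phi_H(m)/2}.$$
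The series converges by Lemma 5(i), and $\Phi_H\ge c\,\Phi_G$. ∎

In the standard monotone coupling, $K(A)$ at parameter $\beta'$ increases almost surely to $K(A)$ at parameter $\beta$ as $\beta'\uparrow\beta$. So $P_\beta(|K(o)|\ge k)$ is left-continuous in $\beta$. By Theorem 4 it converges to $\theta$ uniformly on $[\beta_0,\infty)$. Hence, under the hypotheses of Theorem 4,
$$\theta\text{ is left-continuous on }(\beta_c,\infty).\tag{7}$$

**Proof of Theorem 1.** *Lower bounds on $\theta_n$.* We claim that
$$\liminf_n\theta_n(\beta_n)\ge\theta(\beta')\qquad\text{whenever }\beta_n\to\beta>\beta'>\beta_c(G,J).\tag{8}$$
We may discard the indices with $\|J_n\|=\infty$.

Define $H_n$ from $(G_n,J_n)$ using the constants $R_0,j_0$ of the limit model. For large $n$, the paths in the definition of the backbone are present in $H_n$. So $H_n$ is connected and transitive, has superlinear growth, and has degree at most $|B_G(2R_0)|$. Lemma 5(i) gives $\Phi_{H_n}(k)\ge c\sqrt k$, with $c$ independent of $n$.

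Put $a=\min(1,\beta'j_0)$ and choose $\varepsilon\in(0,1]$ with $e^{6\varepsilon}\beta'<\beta$. By Lemma 6, choose $b$ so that $P_{\beta'}(|K(B)|<\infty)<\delta(\varepsilon)$ for all $B\subset V$ of size $b$. Fix $N\ge N_*(a,c,\varepsilon,b)$.

The event $|K(B)|\ge N$ is the increasing union over $R$ of the events that it holds inside $B_G(R)$. For fixed $R$, the corresponding probabilities in $(G_n,J_n)$ converge. There are finitely many subsets of $B_G(2R_0b)$, and a symmetry carries any $H_n$-path with $b$ vertices into $B_{G_n}(2R_0b)$. Hence $\beta'J_n$ satisfies $\mathsf{Big}(\varepsilon,b,N)$ for large $n$. In the same way,
$$\liminf_nP_{\beta'J_n}(|K(o)|\ge N)\ge\theta(\beta').$$
Proposition 9 gives $\liminf_n\theta_n(\beta_n)\ge\theta(\beta')-f(N)$. Letting $N\to\infty$ proves (8), and (a) follows.

The inequality of Lemma 5(i) for the graphs $G_n$ passes to $G$, so $G$ has superlinear growth. Thus (7) and (8) give $\liminf_n\theta_n(\beta_n)\ge\theta(\beta)$ when $\beta>\beta_c$. The same inequality is trivial when $\theta(\beta)=0$.

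*The reverse bounds.* These are standard, and trivial if $\|J\|=\infty$. Suppose that $\|J_n\|\to\|J\|<\infty$. For $x\in S\subseteq B_G(R)$, subtracting the weight inside $S$ from the total weight gives
$$J_n(\iota_nx,\,V_n\setminus\iota_nS)\to J(x,V\setminus S).\tag{9}$$
It follows that $P_{\beta_nJ_n}(K(o)=\iota_nS)\to P_{\beta J}(K(o)=S)$. Summing over $S\subseteq B_G(R)$ and letting $R\to\infty$ gives $\limsup_n\theta_n(\beta_n)\le\theta(\beta)$.

Duminil-Copin and Tassion [9] proved that, for a summable transitive kernel, $\beta_c$ is the supremum of the $\beta$ for which some finite $S\ni o$ satisfies
$$\varphi_\beta(S):=\sum_{x\in S,\,y\notin S}(1-e^{-\beta J(x,y)})\,P_\beta(o\leftrightarrow x\text{ inside }S)<1 .$$
Take such $\beta$ and $S$ for $(G,J)$. Choose $R$ with $S\subseteq B_G(R)$ and $\varphi_\beta(S)+\beta J(S,V\setminus B_G(R))<1$. By (9) applied to the set $B_G(R)$, we have $\varphi_\beta(\iota_nS)<1$ in $(G_n,J_n)$ for large $n$. Therefore $\liminf_n\beta_c(G_n,J_n)\ge\beta_c(G,J)$. ∎

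## 5. An entropy inequality

The next lemma says that conditioning two clusters to be distinct cannot push both of them away from a set they are likely to reach.

**Lemma 10.** *Consider $P=P_w$ for arbitrary weights on a countable set. Let $s\ne t$ be vertices and let $A_s,A_t,B$ be finite sets. Put*
$$\mathcal A=\{s\leftrightarrow A_s,\ t\leftrightarrow A_t,\ s\not\leftrightarrow t\},\qquad\mathcal N=\{B\not\leftrightarrow\{s,t\}\}.$$
*Then $P(\mathcal A\cap\mathcal N)\le P(\mathcal N)^{1/8}P(\mathcal A)$.*

*Proof.* Along an exhaustion by finite vertex sets, the indicators of these events converge pointwise. So we may assume that the vertex set is finite. We may also assume $P(\mathcal A\cap\mathcal N)>0$. Write $\mathrm{KL}$ for relative entropy.

*Step 1: a one-variable bound.* For $p\in(0,1)$ and $\alpha\in[0,1]$, let
$$\psi_p(\alpha)=\mathrm{KL}\big(\mathrm{Ber}(p(1-\alpha))\,\big\|\,\mathrm{Ber}(p)\big).$$
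Then $\psi_p(0)=\psi_p'(0)=0$ and $\psi_p''(\alpha)=p/\big((1-\alpha)(1-p+p\alpha)\big)$. Fix $\alpha$ and put $m(x)=p/(1-p+p\alpha x)$, a nonincreasing function. Taylor's formula gives
$$\psi_p(\alpha)=\alpha^2\int_0^1\frac{1-x}{1-\alpha x}\,m(x)\,dx\le\alpha^2\int_0^1m(x)\,dx,$$
$$\psi_p(\alpha/2)\ge\frac{\alpha^2}4\int_0^1(1-x)\,m(x)\,dx\ge\frac{\alpha^2}8\int_0^1m(x)\,dx .$$
The last step is Chebyshev's integral inequality. So $\psi_p(\alpha)\le8\psi_p(\alpha/2)$, and convexity gives
$$\psi_p(\alpha+\alpha')\le4\psi_p(\alpha)+4\psi_p(\alpha')\qquad(\alpha+\alpha'\le1).\tag{10}$$

*Step 2: the entropy of the exploration.* Let $\nu=P(\cdot\mid\mathcal A\cap\mathcal N)$. Explore $K(B)$, and let $\tau$ be the transcript of tests and answers. Write $Q^\tau$ for the law of $\tau$ under a measure $Q$. Let $e_i$ be the $i$th tested pair, $v_i$ its head and $p_i$ its original probability. Let $\mathcal F_i$ be the information available just before this test. Sums over $i$ run over the tests performed.

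The event $\mathcal A\cap\mathcal N$ is determined by the vertex sets $K(s)$ and $K(t)$. Given these sets, the pairs leaving them are closed, and the pairs meeting neither have their original product law. Therefore
$$\nu\big(e_i\text{ open}\mid\mathcal F_i,K(s),K(t)\big)=p_i\big(1-\mathbf 1_{v_i\in K(s)}-\mathbf 1_{v_i\in K(t)}\big).\tag{11}$$
Put $\alpha_i^s=\nu(v_i\in K(s)\mid\mathcal F_i)$, and define $\alpha_i^t$ likewise. The transcript determines $\mathcal N$, and $\nu(\mathcal N)=1$. So the chain rule for relative entropy and (11) give
$$\log\frac1{P(\mathcal N)}\le\mathrm{KL}(\nu^\tau\|P^\tau)=E_\nu\sum_i\psi_{p_i}(\alpha_i^s+\alpha_i^t).\tag{12}$$

*Step 3: bounding the part due to $K(t)$ by conditioning on $K(s)$.* Fix $S$ with $\nu(K(s)=S)>0$, and let $\nu_S=\nu(\cdot\mid K(s)=S)$. Let $Q_S$ be percolation with all pairs meeting $S$ closed, and let $I=\{t\leftrightarrow A_t\}$. Then $\nu_S^\tau$ is the law of $\tau$ under $Q_S(\cdot\mid I\cap\mathcal N)$.

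Consider a transcript $\tau_0$ in the support of $\nu_S^\tau$, with final cluster $C$. It shows that $C$ has closed boundary and does not contain $t$, and it tests no pair disjoint from $C$. Hence $Q_S(I\mid\tau=\tau_0)=Q_{S\cup C}(I)\le Q_S(I)$. By Bayes' formula,
$$\frac{\nu_S(\tau=\tau_0)}{Q_S(\tau=\tau_0)}\le\frac1{Q_S(\mathcal N\mid I)}=\frac1{P(\mathcal N\mid\mathcal A,\,K(s)=S)} .$$
So $\mathrm{KL}(\nu_S^\tau\|Q_S^\tau)$ is at most the logarithm of the right side. Averaging over $S$ and using Jensen's inequality,
$$\sum_S\nu(K(s)=S)\,\mathrm{KL}(\nu_S^\tau\|Q_S^\tau)\le\log\sum_S\frac{P(K(s)=S\mid\mathcal A)}{P(\mathcal N\mid\mathcal A)}\le\log\frac1{P(\mathcal N\mid\mathcal A)}.\tag{13}$$

Put $\tilde\alpha_i=\nu(v_i\in K(t)\mid\mathcal F_i,K(s))$. If $v_i\in S$, then $e_i$ is closed under both $\nu_S$ and $Q_S$, and $\tilde\alpha_i=0$. Otherwise, by (11), its conditional probabilities of being open are $p_i(1-\tilde\alpha_i)$ and $p_i$ respectively. By the chain rule, the left side of (13) equals $E_\nu\sum_i\psi_{p_i}(\tilde\alpha_i)$.

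Since $E_\nu[\tilde\alpha_i\mid\mathcal F_i]=\alpha_i^t$ and $\psi_p$ is convex, we obtain
$$E_\nu\sum_i\psi_{p_i}(\alpha_i^t)\le\log\frac1{P(\mathcal N\mid\mathcal A)} .$$
The same holds with $s$ and $t$ exchanged. With (10) and (12), this gives
$$\log\frac1{P(\mathcal N)}\le8\log\frac1{P(\mathcal N\mid\mathcal A)},$$
which is the claim. ∎

## 6. Proof of Theorem 2

Let $G$ have at least cubic growth, let $J$ be irreducible, and let $H$ be the backbone. Fix $a>0$ and an integer $r\ge1$. Let $B_x$ be the $H$-ball of radius $r$ about $x$. For $h>0$, define
$$u(h)=E_\beta\big[e^{-h|K(B_o)|}\big],\qquad\chi(h)=E_\beta\big[|K(o)|\,e^{-h|K(o)|}\big],$$
where infinite clusters contribute $0$. The following criterion needs no increase of $\beta$.

**Proposition 11.** *There is $h_0=h_0(H,a,r)>0$ such that if $\beta j_0\ge a$ and $u(h_0)\le2^{-81}$, then $\theta(\beta)>0$.*

*Proof.* Constants $C$ depend only on $H$, $a$ and $r$. Let $w=\beta J$ and $p_e=1-e^{-w(e)}$. Add a ghost vertex $g$, joined to every vertex with weight $h\in(0,1]$, and write $P^h$ for the resulting law. Then
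$$u(h)=P^h(B_x\not\leftrightarrow g)\ \text{ for every }x,\qquad\chi(h)=\sum_{x\in V}P^h(o\leftrightarrow x,\ o\not\leftrightarrow g).$$

*Step 1: there are few pivotal pairs.* Call a pair $e\subset V$ *closed pivotal* if $o\not\leftrightarrow g$, one endpoint of $e$ is connected to $o$, and the other is connected to $g$. We claim that
$$\sum_ew(e)\,P^h(e\text{ is closed pivotal})\le h^{-1/2}.\tag{14}$$
By Fatou's lemma it suffices to prove this with $V$ replaced by a finite subset containing $o$.

Explore the cluster of $o$ in $V$. Check the pair $\{x,g\}$ as soon as a vertex $x$ is reached, starting with $x=o$, and stop if it is open. Let $\omega_e$ be the indicator that $e$ is open, and put
$$M=\sum_{e\subset V\text{ tested}}\frac{w(e)}{p_e}(p_e-\omega_e).$$
Orthogonality of martingale increments and the inequality $x^2e^{-x}\le(1-e^{-x})^2$ give
$$E[M^2]=E\sum_{e\text{ tested}}\frac{w(e)^2(1-p_e)}{p_e}\le E\sum_{e\text{ tested}}p_e .$$
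The right side is the expected number of open tests. A $k$th open test requires the first $k$ ghost pairs checked to be closed. So $E[M^2]\le\sum_{k\ge1}e^{-hk}\le1/h$.

Let $F=\mathbf 1_{o\not\leftrightarrow g}$. The exploration determines $F$, so $F\mathbf 1_{e\text{ untested}}$ does not depend on $\omega_e$. Hence
$$E[FM]=\sum_{e:\,w(e)>0}\frac{w(e)}{p_e}E[F(p_e-\omega_e)]=\sum_ew(e)\,P^h(e\text{ is closed pivotal}).$$
The Cauchy–Schwarz inequality gives (14).

*Step 2: adjacent balls.* Define
$$\mathcal A(x,y)=\{o\leftrightarrow B_x\cup B_y,\ \ g\leftrightarrow B_x\cup B_y,\ \ o\not\leftrightarrow g\},\qquad q(x,y)=P^h(\mathcal A(x,y)).$$
Let $x\sim y$ be adjacent in $H$. On $\mathcal A(x,y)$, take a shortest $H$-path $\pi$ inside $B_x\cup B_y$ from the cluster of $o$ to the cluster of $g$. Its interior vertices lie in neither cluster. So opening all its edges except the last makes the last edge closed pivotal.

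For fixed $\pi$, the event that this operation makes the last edge closed pivotal is independent of the edges being opened. Its probability is therefore at most $(1-e^{-a})^{-2|B_o|}$ times the probability that the last edge is closed pivotal. Each edge arises from a bounded number of triples $(x,y,\pi)$. So (14) gives
$$\sum_x\sum_{y\sim x}q(x,y)\le Ch^{-1/2}.\tag{15}$$

*Step 3: chaining.* In Steps 3 and 4, assume $u(h)\le2^{-80}$. Apply Lemma 10 with $s=o$, $t=g$, $A_s=A_t=B_x\cup B_y$ and $B=B_z$. For all $x,y,z$ it gives
$$P^h\big(\mathcal A(x,y),\ B_z\not\leftrightarrow\{o,g\}\big)\le2^{-10}q(x,y).$$

Take any vertices $x=z_0,\dots,z_l=y$ with $1\le l\le256$. Suppose $\mathcal A(x,y)$ occurs and every $B_{z_i}$ is connected to $\{o,g\}$. Then some $\mathcal A(z_{i-1},z_i)$ occurs, since otherwise all the balls would meet only one and the same of the two clusters. As $257\cdot2^{-10}<1/2$, we obtain
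$$q(x,y)\le2\sum_{i=1}^lq(z_{i-1},z_i).$$

By induction on $j$, an $H$-walk $x_0,\dots,x_m$ with $1\le m\le256^j$ satisfies $q(x_0,x_m)\le2^j\sum_iq(x_{i-1},x_i)$. Consequently,
$$q(x_0,x_m)\le2R^{1/8}\sum_{i=1}^mq(x_{i-1},x_i)\qquad(1\le m\le R).\tag{16}$$

*Step 4: bounding $\chi$.* Apply Lemma 10 with $s=o$, $t=g$, $A_s=\{x\}$, $A_t=\{g\}$ and $B=B_y$. Given $o\leftrightarrow x$ and $o\not\leftrightarrow g$, the ball $B_y$ is connected to $g$ or to $o$ with probability at least $1/2$. Thus
$$\tfrac12P^h(o\leftrightarrow x,\ o\not\leftrightarrow g)\le q(x,y)+P^h(o\leftrightarrow x,\ o\leftrightarrow B_y,\ o\not\leftrightarrow g).$$

Let $y$ be the endpoint of the walk $\gamma_x$ of Lemma 5(ii), independent of the percolation. Average over $\gamma_x$ and sum over $x$. The left side becomes $\chi(h)/2$.

By (16), Lemma 5(ii) and (15), the first term on the right contributes at most $CR^{9/8}h^{-1/2}$.

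For the second term, at most $|B_o||K(o)|$ vertices $y$ have $B_y\cap K(o)\ne\emptyset$. So it contributes at most
$$CR^{-3}E_\beta\big[|K(o)|^2e^{-h|K(o)|}\big]\le CR^{-3}h^{-2}.$$

Taking $R=\lceil h^{-2/5}\rceil$ gives $\chi(h)\le Ch^{-19/20}$.

*Step 5: integration.* The function $u$ is differentiable and nonincreasing on $(0,\infty)$. By transitivity,
$$-u'(h)=E_\beta\big[|K(B_o)|\,e^{-h|K(B_o)|}\big]\le|B_o|\,\chi(h).$$
So there is $C_1=C_1(H,a,r)$ such that $-u'(h)\le C_1h^{-19/20}$ whenever $h\le1$ and $u(h)\le2^{-80}$.

Choose $h_0\le1$ with $20C_1h_0^{1/20}<2^{-81}$. If $u(h_0)\le2^{-81}$, integration shows that $u$ cannot reach $2^{-80}$ as $h$ decreases from $h_0$ to $0$. Hence
$$P_\beta(|K(B_o)|<\infty)=\lim_{h\downarrow0}u(h)\le2^{-80},$$
and so $\theta(\beta)>0$. ∎

**Proof of Theorem 2.** Suppose $\theta(\beta)>0$, so that $\beta>0$. By Lemma 6, choose $r$ with $P_\beta(|K(B_o)|<\infty)<2^{-81}$. Let $a=\beta j_0/2$, and take $h_0$ from Proposition 11. Then $u(h_0)<2^{-81}$ at parameter $\beta$.

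By the monotone coupling, $u(h_0)$ is left-continuous in $\beta$. So the same inequality holds at some $\beta'\in(\beta/2,\beta)$, and Proposition 11 gives $\theta(\beta')>0$. Thus $\theta(\beta)>0$ implies $\beta>\beta_c$. ∎
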